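\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\begin{document}

\title[Twisted multiplicativity and reciprocity laws]{Twisted multiplicativity, reciprocity laws\\ and signs of Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete exponential sum with squarefree modulus $c$ factors as $\prod_{p\mid c}f_p(\overline{c/p})$. We let the $f_p$ be arbitrary functions bounded by $1$, and average the product over $c=mn$ with $m,n\leqslant x$. We prove that, apart from characters, a non-zero mean has only two possible sources: quadratic reciprocity, and the congruence $\overline m/n+\overline n/m\equiv1/mn$. We also prove that the mean always exists when the $f_p$ are real. These are analogues for twisted multiplicativity of the theorems of Hal\'asz and Wirsing. In particular, the signs of the Kloosterman sums $S(a,1;mn)$ are equidistributed, and independent for distinct $a$. No automorphic forms are used.
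\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kloosterman sum
\[S(a,b;c)=\sideset{}{^*}\sum_{u\bmod c}e\Big(\frac{au+b\overline u}{c}\Big)\]
is real, and Weil's bound gives $|S(a,1;p)|\leqslant2\sqrt p$. When $p$ is large and $a$ varies, the normalized values follow the semicircle law, by a theorem of Katz \cite{Ka2}. The central open problem is to vary the modulus instead.

\begin{conjecture}[Katz \cite{Ka1}]\label{conj}
For fixed $a\neq0$, the numbers $S(a,1;p)/\sqrt p$ equidistribute for the semicircle measure on $[-2,2]$ as $p$ runs over the primes.
\end{conjecture}

It is not known that both signs occur infinitely often. Using sieve methods and the Kuznetsov formula, Fouvry and Michel \cite{FM2} found both signs among squarefree moduli with at most 23 prime factors. This number was lowered to 18, 15, 10 and 7 in \cite{SF,Ma,Xi1,Xi2}, and to 6, 5 and 4 in \cite{ZZ,Xia,XL}. It now stands at 3, by work of Matom\"aki and Xi \cite{MX}, of Hu, Liu and Zhang \cite{HLZ}, and of Liu (see \cite{MX}). Li and Zhong \cite{LZ} showed that the two signs are equally frequent for certain weights, built from constellations of primes and supported on products of three primes.

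All of these works face the same difficulty. For squarefree $c$ we have
\begin{equation}\label{eq:crt}
S(a,1;c)=\prod_{p\mid c}S(ay_p,y_p;p),\qquad y_p=\overline{c/p}\bmod p.
\end{equation}
Katz's theory describes each factor, and often all but one of them jointly. It does not exclude a conspiracy among all the factors. For this reason, mean value estimates based on \eqref{eq:crt} alone have mostly concerned absolute values \cite{FM1,KS,Xi3}. In this paper we determine which conspiracies are possible.

By a \emph{family} we mean a sequence $\f=(f_p)$ of arbitrary functions $f_p:\F_p^\times\to\mathbb C$ with $|f_p|\leqslant1$. For squarefree $c$ and $y$ invertible modulo $c$, put
\[F(y;c)=\prod_{p\mid c}f_p\big(y\,\overline{c/p}\big),\qquad F(c)=F(1;c),\]
and let $F$ vanish when $c$ is not squarefree. We study the mean value
\[M(x)=\frac1{x^2}\sum_{m,n\leqslant x}F(mn).\]

Two conspiracies are classical. If $f_p(y)=e(ty/p)$ with $t\in\mathbb Z$, then $F(c)=e(t/c)$, which tends to $1$. If $f_p$ is the quadratic Gauss sum
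\[\gamma_p(y)=\frac1{\sqrt p}\sum_{u\bmod p}e\Big(\frac{yu^2}p\Big),\]
then $F(c)\in\{1,i\}$ for odd squarefree $c$; this is quadratic reciprocity. In both examples the factors oscillate, and yet $M(x)$ has a non-zero limit. Our main theorem says that there are essentially no other examples. Write
\[\langle f_p,f'_p\rangle=\frac1{p-1}\sum_{y\in\F_p^\times}f_p(y)\overline{f'_p(y)},\qquad
\f\approx\f'\iff\sum_p\frac{1-\Re\langle f_p,f'_p\rangle}p<\infty .\]

\begin{theorem}\label{thm:1}
Let $\f$ be any family.

{\rm(i)} If $M(x)$ does not tend to $0$, then there are complex numbers $g(p)$ of modulus $1$, exponents $\kappa_p\in\{0,1\}$ and residues $a_p$ such that
\begin{equation}\label{eq:abelian}
\f\approx\Big(g(p)\leg yp^{\kappa_p}e\Big(\frac{a_py}p\Big)\Big)_p .
\end{equation}

{\rm(ii)} If $\liminf_{x\to\infty}|M(x)|>0$, then there are a Dirichlet character $\psi$, a real number $\beta$, an exponent $\kappa\in\{0,1\}$ and a rational number $t$ such that
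\begin{equation}\label{eq:standard}
\f\approx\Big(\psi(p)p^{i\beta}\gamma_p(y)^\kappa e\Big(\frac{ty}p\Big)\Big)_p .
\end{equation}
\end{theorem}

When each $f_p$ is constant, $F$ is multiplicative and part (ii) follows from Hal\'asz's theorem \cite{Ha}. Theorem \ref{thm:1} may also be viewed as a statistical counterpart over $\mathbb Q$ of Moore's uniqueness theorem for reciprocity laws \cite{Moo}. It assumes no algebraic property of the $f_p$, and it asks only for a non-zero correlation in place of an identity.

For real families both reciprocity laws drop out, and we obtain an analogue of Wirsing's theorem \cite{Wi}.

\begin{theorem}\label{thm:2}
If every $f_p$ is real, then $\lim_{x\to\infty}M(x)$ exists. It is $0$ unless $\f\approx(\psi(p))_p$ for a real Dirichlet character $\psi$.
\end{theorem}

Hence the signs of a non-vanishing real exponential sum equidistribute over the squarefree moduli $mn$ as soon as each sign has frequency bounded below modulo each large prime. For Kloosterman sums this gives the following.

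\begin{theorem}\label{thm:3}
Let $a_1,\dots,a_s$ be distinct non-zero integers. Among the pairs $m,n\leqslant x$ with $mn$ squarefree, each of the $2^s$ sign patterns of $(S(a_i,1;mn))_{i\leqslant s}$ has frequency $2^{-s}+o(1)$ as $x\to\infty$.
\end{theorem}

Some restriction on the moduli is necessary. The values $f_p(\overline s)$ with $s<p$ can be chosen, one prime after another, so that the numbers $F(ps)$ have any prescribed signs. Such moduli $ps$ make up a proportion $\log2>\frac12$ of the squarefree integers. Thus Theorem \ref{thm:2} is false for the plain average over $c\leqslant x$.

A typical modulus $mn$ has about $2\log\log x$ prime factors, and the proof needs this. We prove nothing about prime moduli: Conjecture \ref{conj} remains open, and so do sign changes for products of two primes.

\medskip
\noindent\textbf{Notation.} The letters $p,\ell$ denote primes, $e(z)=e^{2\pi iz}$, and $\mu,\varphi,\tau$ are the M\"obius, Euler and divisor functions. A rational number with denominator prime to $p$ is read modulo $p$ where appropriate. Thus $F(y;mn)=F(y/n;m)F(y/m;n)$ for $(m,n)=1$. A set of primes is \emph{thin} if the sum of its reciprocals converges. The relation $\approx$ is transitive, and is unaffected by changes on a thin set. We use three standard facts.
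\begin{itemize}
\item The series $\sum_p(1-\Re\,\psi(p)p^{i\beta})/p$ diverges unless $\psi$ is principal and $\beta=0$.
\item (Hal\'asz) A multiplicative $h$ with $|h|\leqslant1$ has mean value $0$ if $\sum_p(1-\Re\,h(p)p^{-i\beta})/p$ diverges for every real $\beta$.
\item (Wirsing) For real $h$, divergence at $\beta=0$ suffices.
\end{itemize}

\section{Outline of the proof}

For odd $p$ put
\[\rho_p=\max_{a\in\F_p,\ \kappa\in\{0,1\}}\Big|\Big\langle f_p,\leg\cdot p^\kappa e\Big(\frac{a\,\cdot}p\Big)\Big\rangle\Big|.\]
Call a family \emph{abelian} if it equals the right side of \eqref{eq:abelian} for all large $p$.

\begin{proposition}\label{prop:1}
If $\sum_p(1-\rho_p)/p=\infty$, then $M(x)\to0$.
\end{proposition}

\begin{proposition}\label{prop:2}
If $\f$ is abelian and $\liminf|M(x)|>0$, then there is $t\in\mathbb Q$ with $a_p\equiv t\pmod p$ outside a thin set of primes.
\end{proposition}

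\begin{proposition}\label{prop:3}
Let $\f$ be abelian, with $a_p\equiv t\pmod p$ for some $t\in\mathbb Q$ and all large $p$. If $M(x)$ does not tend to $0$, then \eqref{eq:standard} holds with this $t$.
\end{proposition}

The main step is as follows. Write the modulus as $qmr$, where $q$ collects the small primes and $m$ is somewhat larger than $r$. The factor modulo $r$ depends only on $m\bmod r$, so Cauchy's inequality removes it, as in \cite[Proposition 7.2]{FM2}. We are left with pairs $m-n=kr$, and we pass from $r$ to the complementary divisor $k$, as in \cite{DFI}. Up to sign, the argument of each $f_p$ with $p\mid mn$ now depends only on $q$, $k$ and the product $mn$. We can therefore hold $mn$ fixed and sum over its factorizations. This produces a complete sum modulo $q$, whose only main terms are the two reciprocity laws.

The factorizations are controlled by a weighted second moment, in the manner of Maier and Tenenbaum \cite{MT}. To the best of our recollection, a symmetrization over prime factors after Cauchy's inequality also appears in OpenAI's 2026 work on Ostmann's problem; we use no result from it. Proposition \ref{prop:2} uses a counting bound familiar from the decoding of Chinese remainder codes \cite{GRS}, and Proposition \ref{prop:3} uses the Daboussi--K\'atai method \cite{Kat}.

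The next lemma lets us pass from one proposition to the next.

\begin{lemma}\label{lm:replace}
Suppose that $|f'_p|=1$ identically for large $p$, and that $\sum_p\delta_p/p<\infty$, where $\delta_p=|1-\langle f_p,f'_p\rangle|$. Let $F_z$ be obtained from $F$ by replacing $f_p$ with $f'_p$ for all $p>z$. Then
\[\lim_{z\to\infty}\limsup_{x\to\infty}\frac1{x^2}\sum_{m,n\leqslant x}|F(mn)-F_z(mn)|=0.\]
\end{lemma}

\begin{proof}
Put $h_p=f_p\overline{f'_p}-1$. As $|1+h_p|\leqslant1$, we have $|h_p|^2\leqslant-2\Re h_p$. Comparing $1+h_p$ with $e^{h_p}$ gives
\[\Big|\prod(1+h_p)-1\Big|\leqslant\Big|\sum h_p\Big|+\sum|h_p|^2.\]
By symmetry it suffices to bound the right side for the primes $p\mid m$, $p>z$, with $h_p$ evaluated at $p/mn$ and taken to be $0$ if $p\mid n$. Fix a squarefree $m\leqslant x$. As $n$ runs modulo $m$, these terms are independent, with means at most $\delta_p$ in modulus and mean squares at most $2\delta_p$. Their contribution, averaged over $n\leqslant x$, is therefore $\ll s+\sqrt s$, where $s=\sum_{p\mid m,\,p>z}\delta_p$. The average of $s$ over $m\leqslant x$ is at most $\sum_{p>z}\delta_p/p$.
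\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Choose $g(p),\kappa_p,a_p$ so that the function $f'_p$ on the right of \eqref{eq:abelian} has $\langle f_p,f'_p\rangle=\rho_p$. Part (i) is then Proposition \ref{prop:1}. For (ii), Lemma \ref{lm:replace} with $z$ large replaces $\f$ by an abelian family that still satisfies the hypothesis. By Proposition \ref{prop:2} and Lemma \ref{lm:replace} again, we may assume $a_p\equiv t$ for all large $p$. Now apply Proposition \ref{prop:3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Suppose that $M(x)$ does not tend to $0$, and choose $f'_p$ as above. If $a_p\neq0$, then $|\langle f'_p,\overline{f'_p}\rangle|=1/(p-1)$, and the real function $f_p$ has correlation $\rho_p$ with both $f'_p$ and $\overline{f'_p}$. Hence $2\rho_p^2\leqslant1+1/(p-1)$. By Proposition \ref{prop:1} these primes form a thin set. So Lemma \ref{lm:replace} and Proposition \ref{prop:3} give \eqref{eq:standard} with $t=0$.

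The conjugate of \eqref{eq:standard} also holds, and $\gamma_p^2=\chi_4(p)$, where $\chi_4$ is the non-principal character modulo $4$. Thus $\beta=0$ and $\psi^2\chi_4^\kappa$ is principal. Evaluating at $-1$ gives $\kappa=0$, so $\psi$ is real. Lemma \ref{lm:replace} now applies with $f'_p=\psi(p)$. Each $F_z$ is a periodic function times $\mu^2$, so its mean value exists. Hence so does that of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
No sum $S(a,b;p)$ vanishes, since it is congruent to $-1$ modulo $1-e(1/p)$. For non-empty $I\subseteq\{1,\dots,s\}$ take $f_p(y)=\prod_{i\in I}\operatorname{sgn}S(a_iy,y;p)$. As $p\to\infty$, the $s$ functions $S(a_iy^2,1;p)/\sqrt p$ of $y\in\F_p^\times$ become independent and semicircular. This is a consequence of Katz's theory \cite{Ka2,FKM}, and is stated in this form in \cite[Lemma 4.2]{LZ}. So $\langle f_p,1\rangle\to0$, and Theorem \ref{thm:2} gives $M(x)\to0$. By \eqref{eq:crt}, every non-empty product of the $s$ signs has mean $0$, which proves the theorem.
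\end{proof}

\section{Divisors: From probabilistic to arithmetic}

\subsection{A random convolution}
Let $\mathcal P$ be a random set of primes containing $p$ with probability $2/(p+2)$. For each $p$ let $(u_p,v_p)$ be a random pair of complex numbers of modulus at most $1$. All these choices are independent. Let $\nu_w$ be the convolution of the measures
\[\tfrac12(u_p\delta_{\log p}+v_p\delta_0),\qquad p\in\mathcal P,\ p\leqslant w,\]
where $\delta_s$ is here the point mass at $s$. Put $d_p(\beta)=1-\Re(p^{i\beta}\,\E u_p\overline{v_p})$ and $\widehat W(\beta)=\int W(s)e^{i\beta s}\ud s$.

\begin{lemma}\label{lm:random}
Let $W$ be bounded, measurable and compactly supported. Suppose that $\sum_pd_p(\beta)/p=\infty$ whenever $\widehat W(\beta)\neq0$. Then $\E\|W*\nu_w\|_1\to0$ as $w\to\infty$.
\end{lemma}

\begin{proof}
Place each element of $\mathcal P\cap[2,w]$ independently in $\mathcal P'$ with probability $9/10$, and otherwise in $\mathcal P''$. Write $\nu_w=\nu'*\nu''$ accordingly. The coefficients of the Dirichlet polynomial $\widehat{\nu'}$ are majorized by those of $\prod_{p\in\mathcal P'}\frac12(p^{i\beta}+1)$. So the majorant principle \cite[Chapter 7, Theorem 3]{Mon} gives, for every integer $j$,
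\[\int_{j-1}^{j+1}|\widehat{\nu'}(\beta)|^2\ud\beta\leqslant3I,\qquad I=\int_{-1}^1\prod_{p\in\mathcal P'}\frac{1+\cos(\beta\log p)}2\,\ud\beta .\]

We claim that
\begin{equation}\label{eq:tight}
\E(I\log w)^{1/2}\ll1.
\end{equation}
The range $|\beta|\log w\leqslant1$ contributes at most $2$ to $I\log w$. For a power of two $T\in[1,\log w]$, let $I_T$ be the part of $I$ with $T\leqslant|\beta|\log w\leqslant2T$. In this range the prime number theorem gives
\[\sum_{w^{1/T}<p\leqslant w}\frac1p=\log T+O(1),\qquad\sum_{w^{1/T}<p\leqslant w}\frac{\cos(\beta\log p)}p\ll1 .\]
Let $H$ be the number of primes of $\mathcal P'$ in $(w^{1/T},w]$, and bound the other factors of the integrand by $1$. With $b=\frac95(1-2^{-1/2})>0.52$, independence yields
\[\E(2^{H/2}I_T\log w)\ll T^{1-b},\qquad\E\,2^{-H/2}\ll T^{-b}.\]
By Cauchy's inequality $\E(I_T\log w)^{1/2}\ll T^{1/2-b}$. Summing over $T$ proves \eqref{eq:tight}.

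Now condition on $\mathcal P'$ and on the pairs $(u_p,v_p)$ with $p\in\mathcal P'$. Every other $p\leqslant w$ lies in $\mathcal P''$ independently, with probability at least $1/10p$. Also $\E|\frac12(u_pp^{i\beta}+v_p)|^2\leqslant1-\frac12d_p(\beta)$. Hence the conditional mean of $|\widehat{\nu''}(\beta)|^2$ is at most $e^Z\phi_w(\beta)$, where
\[Z=\sum_{p\in\mathcal P'}\frac1p,\qquad\phi_w(\beta)=\exp\Big(-\sum_{p\leqslant w}\frac{d_p(\beta)}{20p}\Big).\]
By Plancherel's formula, the conditional mean of $\|W*\nu_w\|_2^2$ is
\[\ll e^ZI\sum_{j\in\mathbb Z}\ \sup_{|\beta-j|\leqslant1}|\widehat W(\beta)|^2\phi_w(\beta).\]
Each term of the series tends to $0$, by Dini's theorem. The series converges even without $\phi_w$, because $\widehat W$ and its derivative lie in $L^2$. So its sum tends to $0$.

Since $\E Z\ll1$, it follows from \eqref{eq:tight} that $\|W*\nu_w\|_2^2\log w\to0$ in probability. The function $W*\nu_w$ is supported in an interval of expected length $O(\log w)$. By Cauchy's inequality $\|W*\nu_w\|_1\to0$ in probability. This norm never exceeds $\|W\|_1$, so the lemma follows.
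\end{proof}

\subsection{Sums over factorizations}
Let $G$ be a bounded Riemann integrable function on $(0,\infty)^2$ with bounded support, and let $(U_p),(V_p)$ be two families. Put
\[\Delta(c)=\mu^2(c)\sum_{mn=c}G\Big(\frac mN,\frac nN\Big)\prod_{p\mid m}U_p(c/p)\prod_{p\mid n}V_p(c/p).\]

\begin{lemma}\label{lm:split}
We have $\sum_c|\Delta(c)|=o(N^2)$ as $N\to\infty$ in each of the following cases.

{\rm(a)} The series $\sum_p(1-\Re\,p^{i\beta}\langle U_p,V_p\rangle)/p$ diverges for every real $\beta$.

{\rm(b)} $U_p=V_p=1$, and $G$ is the difference of the indicator functions of two rectangles $(0,A]\times(0,B]$ of equal area.
\end{lemma}

\begin{proof}
Fix $w$ and write $c=c_1c_2$, where $c_1$ collects the primes up to $w$. Apply the triangle inequality to the sum over factorizations $c_2=m_2n_2$, and then drop the condition that $c_2$ be squarefree. As $N\to\infty$, the point $(m_2/N,n_2/N)$ and the residues $c/p\in\F_p^\times$ for $p\mid c_1$ become independent and uniform. Hence $\limsup N^{-2}\sum_c|\Delta(c)|$ is at most
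\[\prod_{p\leqslant w}\Big(1-\frac1p\Big)^2\sum_{c_1}\E\iint\Big|\sum_{m_1n_1=c_1}G(m_1a,n_1b)\prod_{p\mid m_1}u_p\prod_{p\mid n_1}v_p\Big|\ud a\,\ud b,\]
where $(u_p,v_p)=(U_p(y),V_p(y))$ with $y$ uniform in $\F_p^\times$.

Substitute $a=e^{-s}$ and $b=\lambda e^s/c_1$, and put $W_\lambda(s)=G(e^{-s},\lambda e^s)$. Since $(1-1/p)^2\leqslant(1+2/p)^{-1}$, the last expression is at most
\[\int_0^\infty\E\|W_\lambda*\nu_w\|_1\,\ud\lambda .\]
Lemma \ref{lm:random} applies to each $W_\lambda$. In case (b) this is because $\widehat{W_\lambda}(0)=0$, while the series diverges for $\beta\neq0$. The integrand is at most $\|W_\lambda\|_1$, which is integrable in $\lambda$. Let $w\to\infty$.
\end{proof}

\section{Proof of Proposition \ref{prop:1}: Upper bound for $M(x)$}\label{sec:4}

\subsection{Initial step: Cauchy's inequality}
Let $\sigma_p$ be the mean of $f_p(y)f_p(-y)$ over $y\in\F_p^\times$. By the transitivity of $\approx$, at most one primitive character $\xi$ satisfies
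\[\sum_p\frac{1-\Re\,\xi(p)p^{i\beta}\sigma_p}p<\infty\quad\text{for some real }\beta.\]
Call it $\xi_0$, and take $\xi_0=1$ if there is none. Let $D$ be its conductor.

Fix $z\geqslant2D$ and $K\geqslant2$, and let $x\to\infty$. Put $P=\prod_{p\leqslant z}p$ and $\eta=\varphi(P)/P$. The symbol $\flat$ restricts variables to be prime to $P$. For $q\mid P$ put $N=x\sqrt{K/q}$ and
\[\Sigma_q=\frac K{\eta^2N^2}\sumf_{m\leqslant N}\ \sumf_{N/K^2<r\leqslant N/K}F(qmr).\]
Separating the primes up to $z$, we have
\[x^2M(x)=\sum_{q_1q_2\mid P}\ \sumf_{m\leqslant x/q_1}\ \sumf_{r\leqslant x/q_2}F(q_1q_2mr).\]
By Lemma \ref{lm:split}(b) we may change the ranges to $m\leqslant N$, $r\leqslant N/K$, with $q=q_1q_2$, at a cost $o(x^2)$. Estimating the terms $r\leqslant N/K^2$ trivially, we get
\begin{equation}\label{eq:M}
|M(x)|\leqslant\eta^2\sum_{q\mid P}\frac{\tau(q)}q|\Sigma_q|+\frac1K+o(1),\qquad\text{where}\quad\eta^2\sum_{q\mid P}\frac{\tau(q)}q\leqslant1.
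\end{equation}

Only terms with $(m,r)=1$ contribute to $\Sigma_q$, and for these
\[F(qmr)=A_r(m)F\Big(\frac1{qm};r\Big),\qquad A_r(m)=F\Big(\frac1{mr};q\Big)F\Big(\frac1{qr};m\Big).\]
The factor $F(1/qm;r)$ depends on $m$ only modulo $r$. Cauchy's inequality over $r$ and the classes modulo $r$ gives
\[|\Sigma_q|^2\ll\frac K{\eta^3N^3}\sumf_{N/K^2<r\leqslant N/K}r\sumf_{\substack{m,n\leqslant N,\ (mn,r)=1\\ m\equiv n\ (r)}}A_r(m)\overline{A_r(n)}.\]
The diagonal contributes $O(1/\eta K)$. The remaining terms are twice the real part of those with $m-n=kr$, $1\leqslant k<K^2$.

In these terms $Kr/N=G_k(m/N,n/N)$, where
\[G_k(a,b)=\frac{K(a-b)}k\quad\text{if }0<b<a\leqslant1\text{ and }K(a-b)\leqslant k<K^2(a-b),\]
and $G_k=0$ otherwise. We have $\iint G_k\leqslant\min(k/K,K/k)$. We shall often use the bound
\begin{equation}\label{eq:ksum}
\sum_{k\equiv0\ (d)}\frac{\min(k/Y,Y/k)}{\varphi(k)}\ll\frac1{\varphi(d)}\qquad(Y>0).
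\end{equation}
For given $k$, the pairs $(m,n)$ with $k\mid m-n$ and with $m,n,(m-n)/k$ prime to $P$ have density
\begin{equation}\label{eq:density}
\frac1k\prod_{p\leqslant z,\ p\mid k}\Big(1-\frac1p\Big)^2\prod_{p\leqslant z,\ p\nmid k}\Big(1-\frac1p\Big)\Big(1-\frac2p\Big)\leqslant\frac{\eta^3}{\varphi(k)}.
\end{equation}
A prime $p$ dividing both $m$ and $n$ exceeds $z$ and divides $k$, and it lowers this density by a factor $p$. By \eqref{eq:ksum}, the terms with $(m,n)>1$ contribute $O(1/z)$.

Suppose now that $(m,n)=1$. Then $(mn,kr)=1$ automatically, and
\[r\equiv-n/k\pmod m,\qquad r\equiv m/k\pmod n.\]
Put $\Psi_k(m,n)=F(1/mr;q)\overline{F(1/nr;q)}$ if $r=(m-n)/k$ is an integer prime to $P$, and $\Psi_k(m,n)=0$ otherwise. This function has period $kP$ in both variables. Put also
\[\Phi_k(m,n)=\mu^2(mn)\prod_{p\mid m}f_p\Big(\frac{-kp}{qmn}\Big)\prod_{p\mid n}\overline{f_p\Big(\frac{kp}{qmn}\Big)}.\]
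We have shown that
\begin{equation}\label{eq:Sigma}
|\Sigma_q|^2\ll\frac1{\eta K}+\frac1z+|T_q|+o(1),
\end{equation}
with an absolute implied constant, where
\[T_q=\frac1{\eta^3N^2}\sum_{k<K^2}\ \sum_{(mn,kP)=1}G_k\Big(\frac mN,\frac nN\Big)\Psi_k(m,n)\Phi_k(m,n).\]

\subsection{Summing over factorizations}
Fix $k$ and $c=mn$, and expand $m\mapsto\Psi_k(m,c/m)$ in characters $\xi$ modulo $kPD$. The coefficients depend on $c$ but are bounded. We apply Lemma \ref{lm:split}(a) with
\[U_p(y)=\xi(p)f_p(-k/qy),\qquad V_p(y)=\overline{f_p(k/qy)}\]
for $p\nmid kP$, and $U_p=V_p=0$ otherwise. Here $\langle U_p,V_p\rangle=\xi(p)\sigma_p$. So every $\xi$ not induced by $\xi_0$ contributes $o(1)$, and
\begin{equation}\label{eq:T}
T_q=\frac1{\eta^3N^2}\sum_{k<K^2}\ \sum_{(mn,kP)=1}G_k\Big(\frac mN,\frac nN\Big)\xi_0(m)B_k(mn)\Phi_k(m,n)+o(1),
\end{equation}
where
\[B_k(c)=\frac1{\varphi(kPD)}\ \sideset{}{^*}\sum_{u\bmod kPD}\Psi_k(u,c/u)\overline{\xi_0(u)}.\]

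By the Chinese remainder theorem, the mean of $\mathbf 1_{(mn,kP)=1}|B_k(mn)|$ over $(m,n)\in\mathbb Z^2$ is a product of local factors. Each is at most the corresponding factor on the left of \eqref{eq:density}. We can do better when $p\mid q$ and $p\nmid2kD$. With $b=kp/q$, the local factor is then
\[\frac1{p^2}\sum_{c\in\F_p^\times}\bigg|\sum_{\substack{uv=c\\ u\neq v}}f_p\Big(\frac b{u(u-v)}\Big)\overline{f_p\Big(\frac b{v(u-v)}\Big)}\bigg|.\]
The two arguments are $y=b/(u^2-c)$ and $y+h$, where $h=b/c$. Since $u^2=c(y+h)/y$, each $y\neq0,-h$ arises from $1+\chi(bhy(y+h))$ values of $u$, where $\chi$ is the Legendre symbol. Set $f_p(0)=0$ and
\[\lambda_p=\max_\pm\frac1{(p-1)(p-2)}\sum_{h\in\F_p^\times}\bigg|\sum_{y\in\F_p}f_p(y)\overline{f_p(y+h)}\big(1\pm\chi(hy(y+h))\big)\bigg|.\]
The local factor is thus at most $\lambda_p(1-1/p)(1-2/p)$.

Write $q'=q/(q,2D)$. Splitting the sum over $k$ according to $(k,q')$ and using \eqref{eq:ksum}, we find
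\begin{equation}\label{eq:Tbound}
\limsup_{x\to\infty}|T_q|\leqslant\sum_k\frac{\min(k/K,K/k)}{\varphi(k)}\prod_{p\mid q',\ p\nmid k}\lambda_p\ll\prod_{p\mid q'}\Big(\lambda_p+\frac1{p-1}\Big).
\end{equation}

\subsection{The complete sum}

\begin{lemma}\label{lm:local}
We have $\lambda_p^2\leqslant\rho_p^2+O(p^{-1/4})$.
\end{lemma}

\begin{proof}
For $\kappa\in\{0,1\}$ and $a\in\F_p$ let $c_\kappa(a)=p^{-1}\sum_yf_p(y)\chi(y)^\kappa e(-ay/p)$. Then $\sum_a|c_\kappa(a)|^2\leqslant1$. The sum over $y$ in $\lambda_p$ equals $p(C_0(h)\pm\chi(h)C_1(h))$, where
\[C_\kappa(h)=\sum_a|c_\kappa(a)|^2e(-ah/p).\]
Apply Cauchy's inequality in $h$. The cross term $p^{-1}\sum_h\chi(h)C_0(h)\overline{C_1(h)}$ is $O(p^{-1/2})$, by the evaluation of Gauss sums. Therefore
\[\lambda_p^2\leqslant\sum_{\kappa,a}|c_\kappa(a)|^4+O(p^{-1/2}).\]
The coefficients of modulus at most $p^{-1/8}$ contribute $O(p^{-1/4})$. There are at most $2p^{1/4}$ others. Distinct functions $\chi(y)^\kappa e(ay/p)$ have inner product $O(p^{-1/2})$, so the Gram matrix of the corresponding functions has norm at most $1+O(p^{-1/4})$. The squares of the moduli of these coefficients thus sum to at most $1+O(p^{-1/4})$. Each modulus is at most $\rho_p$, and the lemma follows.
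\end{proof}

\subsection{Conclusion}
Using $s\leqslant(1+s^2)/2$ twice, we deduce from Lemma \ref{lm:local} that
\[\Big(\lambda_p+\frac1{p-1}\Big)^{1/2}\leqslant1-\frac{1-\rho_p}4+O(p^{-1/4}).\]
Insert \eqref{eq:Sigma} and \eqref{eq:Tbound} in \eqref{eq:M}, and let $K\to\infty$. This gives
\[\limsup_{x\to\infty}|M(x)|\ll_Dz^{-1/2}+\exp\Big(-\frac12\sum_{2<p\leqslant z}\frac{1-\rho_p}p\Big).\]
Letting $z\to\infty$ proves Proposition \ref{prop:1}.

\section{Proof of Proposition \ref{prop:2}: Rationality of the frequencies}

We now exploit the sum over $k$ in \eqref{eq:T}. For this we need a standard minor arc estimate.

\begin{lemma}\label{lm:minor}
There is an absolute constant $C$ with the following property. Let $h$ be multiplicative with $|h(p^j)|\leqslant2p/(p-1)$. Suppose that $|\theta-a/v|\leqslant v^{-2}$, where $(a,v)=1$ and $(\log Z)^C\leqslant v\leqslant Z(\log Z)^{-C}$. Then
\[\sum_{k\leqslant Z}h(k)e(k\theta)\ll Z(\log Z)^{-1/2}.\]
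\end{lemma}

\begin{proof}
Let $\mathcal I=[(\log Z)^C,Z^{1/3}]$. By the usual bound for non-negative multiplicative functions \cite[Theorem 01]{HT}, the $k$ with no prime factor in $\mathcal I$ contribute
\[\ll\frac Z{\log Z}\exp\Big(\sum_{p\leqslant Z,\ p\notin\mathcal I}\frac2p\Big)\ll\frac{Z(\log\log Z)^2}{\log Z}.\]
Those divisible by the square of a prime of $\mathcal I$ contribute $O(Z(\log Z)^{1-C})$. Up to an error of the same size, the rest of the sum is
\[\sum_{p\in\mathcal I}\ \sum_{l\leqslant Z/p}h(p)\,\frac{h(l)}{1+|\{\ell\in\mathcal I:\ell\mid l\}|}\,e(pl\theta).\]
Split $p$ into dyadic ranges. Vinogradov's estimate for bilinear forms \cite[Chapter 13]{IK} bounds the range $p\sim L$ by
\[Z(\log Z)^{O(1)}\Big(\frac1L+\frac LZ+\frac1v+\frac vZ\Big)^{1/2}\ll Z(\log Z)^{O(1)-C/2}.\]
This suffices if $C$ is large.
\end{proof}

\subsection{Small residues for many moduli}
Suppose that $|M(x)|\geqslant\delta>0$ for large $x$. Fix $z$ large in terms of $\delta$ and $D$, and such that $f_p$ has the form \eqref{eq:abelian} for all $p>z$. In this subsection constants may depend on $\delta$ and $z$, but not on $K$. We take $K$ large, and $x$ large in terms of $K$. By \eqref{eq:M} and \eqref{eq:Sigma}, some $q\mid P$ has $|T_q|\gg1$.

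For squarefree $c$ prime to $P$, let $c^*$ be the product of the $p\mid c$ with $\kappa_p=1$. Define $b_c\bmod c$ by $qb_c\equiv a_p\pmod p$ for $p\mid c$, and put $\theta_c=b_c/c$. For $c=mn$, the number $\Phi_k(m,n)$ is $\leg k{c^*}e(-k\theta_c)$ times a factor of modulus $1$ independent of $k$. So \eqref{eq:T} gives
\begin{equation}\label{eq:R}
\frac1{N^2}\sumf_{n<m\leqslant N}\mu^2(mn)|R(m,n)|\gg1,
\end{equation}
where, with $Y=K(m-n)/N$,
\[R(m,n)=\sum_{\substack{Y\leqslant k<KY\\(k,c)=1}}\frac YkB_k(c)\leg k{c^*}e(-k\theta_c).\]

Write $k=k_0k_1$, where $k_0$ is composed of primes up to $z$ and $(k_1,P)=1$. The function $\Psi_k(u,c/u)$ is supported on $u^2\equiv c\pmod k$. Hence
\begin{equation}\label{eq:B}
B_k(c)=\frac{b(k_0,k_1,c)}{k_0\varphi(k_1)}\prod_{p\mid k_1}\Big(1+\leg cp\Big),
\end{equation}
where $b(k_0,k_1,c)\ll1$ depends on $k_1$ only modulo $P$.

For two values $k,k'$, multiply the two products in \eqref{eq:B} and average over the residue classes of $m,n$. The result is at most $\tau((k,k'))$. By \eqref{eq:ksum}, the mean square of $R(m,n)$ is therefore
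\begin{equation}\label{eq:R2}
\ll\sup_{Y>0}\sum_d\bigg(\sum_{k\geqslant Y,\ d\mid k}\frac Y{k\varphi(k)}\bigg)^2\ll1.
\end{equation}
In particular the pairs with $Y<K^{3/4}$ contribute $O(K^{-1/8})$ to \eqref{eq:R}. Similarly, the terms with $k_0>\log K$ contribute $O(\sum_{k_0>\log K}1/k_0)$, which tends to $0$ as $K\to\infty$.

Consider one of the remaining pairs, and suppose that it does \emph{not} satisfy
\begin{equation}\label{eq:major}
\|v\theta_c\|\leqslant K^{-1/2}\quad\text{for some }1\leqslant v\leqslant(\log K)^{C+2},
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. Let $k_0\leqslant\log K$. By Dirichlet's theorem, $k_0\theta_c$ is within $1/vK^{1/2}$ of a reduced fraction with denominator $v\leqslant K^{1/2}$. As \eqref{eq:major} fails, $v>(\log K)^{C+1}$. So Lemma \ref{lm:minor} applies to $-k_0\theta_c$ for all $Z\in[K^{2/3},K^2]$. Expand $b(k_0,k_1,c)$ in characters of $k_1$ modulo $P$, and sum over $k_1$ by parts. The contribution of $k_0$ to $R(m,n)$ is then $O(k_0^{-1}(\log K)^{-1/2})$, and the total over $k_0$ is negligible.

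By \eqref{eq:R}, \eqref{eq:R2} and Cauchy's inequality, at least $\delta_1N^2$ pairs satisfy \eqref{eq:major}, where $\delta_1>0$ is independent of $K$. For each of them there are $v\leqslant(\log K)^{C+2}$ and an integer $s$ with
\begin{equation}\label{eq:small}
|s|\leqslant N^2K^{-1/2},\qquad qs\equiv va_p\pmod p\quad\text{for all }p\mid mn.
\end{equation}

\subsection{From many residues to one}
Fix $\varepsilon>0$ small in terms of $\delta_1$, and then fix $K$ large. Put
\[X_0=K^\varepsilon,\qquad Y_0=K^{1/3},\qquad X_{i+1}=Y_i^2,\qquad Y_{i+1}=\exp(\log^2X_{i+1}).\]
Let $J$ be the least index with $X_J\geqslant\log^2N$, so that $Y_J=N^{o(1)}$. Below, $L$ and $L'$ denote powers of two. Discard the pairs for which one of the following holds:
\begin{itemize}
\item $mn<\varepsilon N^2$;
\item $m$ has no prime factor in $(X_i,Y_i]$, for some $i\leqslant J$;
\item $mn$ has more than $L^{1/2}$ prime factors in $(L,2L]$, for some $L\geqslant X_0/2$.
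\end{itemize}
By the upper bound sieve and Markov's inequality, their proportion is
\[\ll\varepsilon\log(1/\varepsilon)+(\log K)^{-1}+X_0^{-1/2}.\]
So for some fixed $v$ there remain at least $\frac12\delta_1(\log K)^{-C-2}N^2$ pairs satisfying \eqref{eq:small}. Call them \emph{good}. A good pair determines its $s$.

Let $\mathcal S(s)=\{p>z:qs\equiv va_p\pmod p\}$. Say that $s$ is \emph{rich at} $L$ if $\mathcal S(s)$ contains at least $L^{9/10}$ primes of $(L,2L]$. Say that $s$ is \emph{$i$-rich} if it is rich at some $L\in[X_i/2,Y_i]$. Every prime of $\mathcal S(s)\cap\mathcal S(s')$ divides $s-s'$. For large $L$ this implies:
\begin{quote}
$(*)$ Suppose that $j$ distinct integers are rich at $L$, and that each of their differences has at most $L^{7/10}$ prime factors in $(L,2L]$. Then $j<2L^{1/10}$.
\end{quote}
Indeed, inclusion--exclusion gives $jL^{9/10}-\binom j2L^{7/10}\leqslant L$, and this fails for $j=\lceil2L^{1/10}\rceil$.

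First we count the good pairs whose $s$ is not $0$-rich. Write $m=\ell m'$ with $\ell\in(X_0,Y_0]\cap(L,2L]$. For given $L$ there are at most $N^2/L$ choices of $(m',n)$. Each determines $s$ through \eqref{eq:small}, because $m'n\geqslant\varepsilon N^2K^{-1/3}$. Then $\ell\in\mathcal S(s)$ has at most $L^{9/10}$ values. Summing over $L$ gives $O(N^2X_0^{-1/10})$ pairs.

Next, for $i<J$, we count the good pairs whose $s$ is $i$-rich but not $(i+1)$-rich. Write $m=\ell m'$ with $\ell\in(X_{i+1},Y_{i+1}]\cap(L,2L]$, and fix $(m',n)$. Two possible values of $s$ differ by $m'nj$ with $0<|j|\leqslant Y_{i+1}$. For $L'\geqslant X_i/2$, this difference has at most
\[L'^{1/2}+2\log Y_{i+1}\leqslant L'^{7/10}\]
prime factors in $(L',2L']$. By $(*)$ there are $O(Y_i^{1/10})$ possible values of $s$, and each allows at most $L^{9/10}$ values of $\ell$. The number of these pairs is thus
\[\ll N^2(Y_i/X_{i+1})^{1/10}=N^2Y_i^{-1/10}.\]

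Altogether, $O(N^2K^{-\varepsilon/10})$ good pairs have an $s$ that is not $J$-rich. For large $K$ this is less than half of all good pairs. From now on constants may depend on $K$.

A non-zero integer of size $O(N^2)$ has $O(\log N)$ prime factors. So by $(*)$ there are only $N^{o(1)}$ integers $|s|\leqslant N^2$ that are $J$-rich. For each of them let $\mathcal D(s)$ be the set of squarefree $m\leqslant N$ composed of primes of $\mathcal S(s)$. We have just seen that $\sum_s|\mathcal D(s)|^2\gg N^2$. For $s\neq s'$ we have $|\mathcal D(s)\cap\mathcal D(s')|\leqslant\tau(|s-s'|)=N^{o(1)}$, so $\sum_s|\mathcal D(s)|\leqslant2N$. Hence $|\mathcal D(s)|\gg N$ for some $s$. By the upper bound sieve,
\[\sum_{p\leqslant N,\ p\notin\mathcal S(s)}\frac1p\ll1.\]

\subsection{Conclusion}
Recall that $N\asymp x$. For every large $x$ we have found a rational number $t(x)=qs/v$, with numerator $O(x^2)$ and denominator $O(1)$, such that
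\[\sum_{p\leqslant x,\ a_p\not\equiv t(x)}\frac1p\ll1 .\]
The numerator of $t(2x)-t(x)$ is $O(x^2)$, and the reciprocals of its prime divisors sum to at least $\log\log x-O(1)$. For large $x$ it must therefore be $0$. So $t(2^j)$ is eventually constant, and Proposition \ref{prop:2} follows.

\section{Proof of Proposition \ref{prop:3}: The quadratic symbols}

Write $t=a/b$ with $b\geqslant1$. Take $z\geqslant2b$ so large that $f_p(y)=g(p)\leg yp^{\kappa_p}e(ty/p)$ for $p>z$. Keep the notation $P$ and $c^*$, and extend $g$ multiplicatively. For $q\mid P$ and squarefree $r$ prime to $P$, we have
\begin{equation}\label{eq:explicit}
F(qr)=F\Big(\frac1r;q\Big)\,e\Big(-\frac{a\overline r}{bq}\Big)\,g(r)\prod_{p\mid r^*}\leg{qr/p}p+O\Big(\frac1r\Big).
\end{equation}
Here we used $\overline{bq}/r+\overline r/bq\equiv1/bqr\pmod1$. The first two factors are periodic in $r$, so they can be expanded in Dirichlet characters.

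Let $\mathcal S_\kappa=\{p>z:\kappa_p=\kappa\}$. Put $h_m(n)=\leg n{m^*}\leg m{n^*}$ if $mn$ is squarefree and prime to $P$, and $h_m(n)=0$ otherwise. By \eqref{eq:explicit}, $M(x)$ is, up to $o(1)$, a fixed linear combination of sums
\begin{equation}\label{eq:bilinear}
\frac1{x^2}\sum_{m,n\leqslant x}\alpha_m\alpha'_nh_m(n),\qquad|\alpha_m|,|\alpha'_n|\leqslant1.
\end{equation}

\begin{lemma}\label{lm:mixed}
If neither $\mathcal S_0$ nor $\mathcal S_1$ is thin, then \eqref{eq:bilinear} tends to $0$, uniformly in the coefficients.
\end{lemma}

\begin{proof}
Let $p_0\neq p_0'$ lie in $\mathcal S_0$, and let $p_1\neq p_1'$ lie in $\mathcal S_1$. Consider a large prime $\ell\equiv1\pmod4$ with
\[\leg{p_0p_0'}\ell=\leg{p_1p_1'}\ell=-1.\]
The real multiplicative function $h_{p_0p_1}h_{p_0'p_1'}$ equals $-1$ at $\ell$, whichever of the two sets contains $\ell$. These primes have positive density. So this function has mean value $0$, by Wirsing's theorem.

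Fix a large $H$. For $\kappa=0,1$, call $\mathcal S_\kappa\cap(2^j,2^{j+1}]$ a \emph{block} if it contains at least $H$ primes. The primes of $\mathcal S_\kappa$ outside the blocks form a thin set. So there is a finite union of blocks $\mathcal A_\kappa\subset\mathcal S_\kappa$ whose reciprocal sum $\mathcal L_\kappa$ is at least $H$. By the Tur\'an--Kubilius inequality, we may insert the weight
\[\frac1{\mathcal L_0\mathcal L_1}\sum_{p_0\in\mathcal A_0}\sum_{p_1\in\mathcal A_1}\mathbf 1_{p_0p_1\mid m}\]
in \eqref{eq:bilinear} at a cost $O(H^{-1/2})+o(1)$.

We may assume that $\alpha_m$ is supported on squarefree $m$. Write $m=p_0p_1l$, so that $h_m=h_{p_0p_1}h_l$. Restrict $p_0$ and $p_1$ to one block each, and apply Cauchy's inequality over $(l,n)$. The quadruples with $p_0=p_0'$ or $p_1=p_1'$ form a proportion at most $2/H$, and the others contribute $o(1)$ by the first paragraph. These two blocks therefore contribute
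\[\ll\frac{H^{-1/2}}{\mathcal L_0\mathcal L_1}\sum_{p_0,p_1}\frac1{p_0p_1}+o(1).\]
Summing over the blocks gives $O(H^{-1/2})+o(1)$, and $H$ is arbitrary.
\end{proof}

Since $M(x)$ does not tend to $0$, Lemma \ref{lm:mixed} shows that $\kappa_p$ equals a constant $\kappa$ outside a thin set. For odd $p$, the function $\gamma_p$ is the Legendre symbol times $1$ or $i$. After using Lemma \ref{lm:replace}, enlarging $z$ and renaming $g$, we may assume that
\[f_p(y)=g(p)\gamma_p(y)^\kappa e(ty/p)\qquad(p>z).\]
The product over $p\mid r^*$ in \eqref{eq:explicit} is then replaced by the $\kappa$-th power of
\[\frac1{\sqrt r}\sum_{u\bmod r}e\Big(\frac{\overline qu^2}r\Big).\]
By the evaluation of Gauss sums and quadratic reciprocity, this depends on $r$ only modulo $4q$. So $M(x)$ is, up to $o(1)$, a fixed linear combination of finitely many sums
\[\frac1{x^2}\sumf_{m\leqslant x/q_1}\ \sumf_{n\leqslant x/q_2}\mu^2(mn)g(mn)\overline{\psi(mn)},\]
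with Dirichlet characters $\psi$. Remove the condition $(m,n)=1$ by M\"obius inversion. By Hal\'asz's theorem, such a sum tends to $0$ unless
\[\sum_p\frac{1-\Re\,g(p)\overline{\psi(p)}p^{-i\beta}}p<\infty\]
for some real $\beta$. This must therefore hold for one of the $\psi$, which is \eqref{eq:standard}. The proof of Proposition \ref{prop:3} is complete.

\end{document}
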